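\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\TC}{T_{\mathbb{C}}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title[Support varieties and weight cells]{On support varieties and weight cells of tilting modules in arbitrary characteristic}
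\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. We determine the support variety of a tilting $G$-module over every finite subgroup scheme of $G$ in terms of its character. This covers all Frobenius kernels $G_r$ and all finite groups of Lie type, with no restriction on $p$ or on the root system. Each point of the cohomological variety determines an element of finite order in a complex torus, and the point lies in the support if and only if the character does not vanish at that element. We then show that these elements classify the prime thick tensor ideals of tilting modules, and that the isolated ones are in bijection with the weight cells.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with maximal torus $T$, Borel subgroup $B$, root system $\Phi$, Weyl group $W$ and Coxeter number $h$. For a finite subgroup scheme $H\subseteq G$ and a finite-dimensional $G$-module $M$, the \emph{support variety} $V_H(M)$ is the support of $\Ext^\bullet_H(M,M)$ over the cohomology ring of $H$. The main examples of $H$ are the Frobenius kernels $G_r$ and the finite groups of Lie type.

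The variety $V_{G_1}(M)$ lies in the restricted nullcone $\mathcal{N}_1=\{x\in\Lie(G)\mid x^{[p]}=0\}$, which has finitely many $G$-orbits. It has been computed for several families of modules, notably the induced modules \cite{NPV}. For general $r$, the variety $V_{G_r}(M)$ lies in the variety of all homomorphisms $\mathbb{G}_{a(r)}\to G$ \cite{SFB}. This is typically reducible, with infinitely many orbits, and much less is known. There are calculations for $SL_2$ \cite{SFB}, and for simple modules of classical groups in large characteristic \cite{So1}. This paper treats the \emph{tilting modules} (cf.\ \cite[Appendix E]{Ja}), for all $H$ and all $p$.

\subsection{}
For $p\geq h$, Humphreys \cite{Hu} conjectured that the $G_1$-support of the indecomposable tilting module $T(\lambda)$ is the closure of the nilpotent orbit attached by Lusztig to the Kazhdan--Lusztig cell of $\lambda$. Hardesty \cite{Ha} proved this in type $A$ for $p>h$, and Cooper \cite{Coo} had treated type $A$ for $p=2$. Achar, Hardesty and Riche \cite{AHR1} proved the conjecture in all types for sufficiently large $p$. Achar and Hardesty \cite{AH} proved a relative version for $p>h$. See \cite{AR} for a survey.

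For quantum groups at a root of unity, results of Ostrik \cite{Os} and Bezrukavnikov \cite{Be} give more. Support varieties classify the thick tensor ideals of tilting modules, and they realize a bijection between weight cells and nilpotent orbits. For $G$ no such statement can hold with $G_1$ alone, because there are infinitely many thick tensor ideals unless $G$ is a torus \cite{An}. Problem 4.3 of \cite{AHR2} asks how weight cells and support varieties are related in this case, and that paper conjectures a classification of the cells for $p>h$. We show that the quantum statements have counterparts in every characteristic, once all Frobenius kernels are used.

\subsection{The character criterion}\label{ss:criterion}
The following notion treats all finite subgroup schemes at once.

\begin{defn}
An \emph{additive point} of $G$ is a homomorphism $y:E\to G$, where $E$ is a finite subgroup scheme of $\Ga$ of order $p^r$, $r\geq1$. The functions $t^i$, $0\leq i<p^r$, form a basis of $k[E]$. Let $d_i$ be the dual basis of the group algebra $kE$, so that $y(t)$ acts on a $G$-module as $\sum_i t^id_i$. Set
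\[
q=p^{r-1},\qquad u=d_q .
\]
Then $u^p=0$, and a $G$-module is \emph{free at $y$} if it is free over $k[u]/(u^p)$.
\end{defn}

Every closed point of the projectivized cohomological variety of $H$ is represented by an additive point $y:E\to H$. It lies in the support of $M$ if and only if $M$ is not free at $y$ (Lemma~\ref{lem:points}). For $H=G_r$ this is the description in \cite{SFB}.

Fix a closed embedding $G\subseteq GL(M_0)$ and a $W$-invariant positive definite rational form on the cocharacters of $T$. A rational cocharacter $\nu$ of $G$ then has a length, and it gives each $G$-module a grading $M=\bigoplus_{w\in\mathbb{Q}}M_w$. Call $\nu$ \emph{adapted} to $y$ if each $d_i$ raises $\nu$-weights on $M_0$ by at least $i$. There is an adapted $\nu$ of minimal length, unique up to conjugacy (Lemma~\ref{lem:adapted}). It is an optimal cocharacter in the sense of Kempf \cite{Ke} and Hesselink \cite{He}. Conjugate it into $T$, let $\TC=\Hom(X(T),\mathbb{C}^\times)$ and $\ii=\sqrt{-1}$, and put
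\[
s_y=\exp(2\pi\ii\,\nu/p^r)\in\TC/W .
\]
Thus $\ch M(s_y)=\sum_w(\dim M_w)\,e^{2\pi\ii w/p^r}$. The main result of the paper is the following.

\begin{thm}\label{thm:main}
Let $M$ be a tilting $G$-module and let $y$ be an additive point of $G$. Then $\ch M(s_y)$ is either zero or a real number $\geq1$, and
\[
M\text{ is free at }y\quad\Longleftrightarrow\quad\ch M(s_y)=0 .
\]
Hence, for every finite subgroup scheme $H\subseteq G$, the variety $V_H(M)$ is the cone over the points represented by those $y:E\to H$ with $\ch M(s_y)\neq0$.
\end{thm}

For a given $H$, only finitely many elements $s_y$ occur. The characters of tilting modules are given in every characteristic by $p$-Kazhdan--Lusztig polynomials \cite{RW}, so the theorem expresses all of these support varieties in terms of those polynomials.

For $x\in\mathcal{N}_1$, let $\phi_x$ be a shortest rational cocharacter for which $x$ has only weights $\geq2$. In good characteristic this is an associated cocharacter \cite{Pr}. In general it is given by the weighted Dynkin diagram of the nilpotent piece containing $x$ \cite{CP}. The case $E=\mathbb{G}_{a(1)}$ of the theorem reads as follows.

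\begin{cor}\label{cor:G1}
For every $p$ and every tilting module $M$,
\[
V_{G_1}(M)=\{x\in\mathcal{N}_1\mid\ch M(\phi_x(e^{\pi\ii/p}))\neq0\}.
\]
In particular, $V_{G_1}(M)$ is the intersection of $\mathcal{N}_1$ with a union of nilpotent pieces.
\end{cor}

\subsection{Weight cells}
A \emph{thick tensor ideal} is a class of tilting modules closed under finite direct sums, direct summands, and tensor products with arbitrary tilting modules. A proper ideal is \emph{prime} if its complement is closed under tensor products. Write $\langle N\rangle$ for the ideal generated by $N$. As in \cite{An,AHR2}, two dominant weights $\lambda,\mu$ lie in the same \emph{weight cell} if $\langle T(\lambda)\rangle=\langle T(\mu)\rangle$. (In \cite{Ha} this term refers to the Kazhdan--Lusztig regions, which are the weight cells of the quantum group.) Set
\[
\Sigma=\{s_y\mid y\text{ an additive point of }G\}\subseteq\TC/W,\qquad
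\cP_s=\{M\text{ tilting}\mid\ch M(s)=0\},
\]
and give $\Sigma$ the analytic topology. The definition of $\Sigma$ does not involve tilting modules.

\begin{thm}\label{thm:cells}
The following statements hold for every $G$ and every $p$.
\begin{enumerate}
\item If $M$ and $N\neq0$ are tilting modules, then $M\in\langle N\rangle$ if and only if $V_{G_r}(M)\subseteq V_{G_r}(N)$ for all $r$.
\item The set $\Sigma$ is compact, and $s\mapsto\cP_s$ is a bijection from $\Sigma$ onto the set of prime thick tensor ideals.
\item For each dominant $\lambda$ there is a unique $s(\lambda)\in\Sigma$ such that, for all tilting modules $N$,
\[
T(\lambda)\in\langle N\rangle\quad\Longleftrightarrow\quad\ch N(s(\lambda))\neq0 .
\]
The map $\lambda\mapsto s(\lambda)$ induces a bijection between the weight cells and the isolated points of $\Sigma$.
\end{enumerate}
\end{thm}

Corollary~\ref{cor:lattice} describes all thick tensor ideals. For $GL_n$, and for simple simply connected groups in good characteristic, Proposition~\ref{prop:explicit} describes $\Sigma$ by homomorphisms $SL_2\to G$.

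\begin{exmp}
Let $G=SL_2$ and $y(t)=\left(\begin{smallmatrix}1&g(t)\\0&1\end{smallmatrix}\right)$, where $g$ is an additive polynomial of degree $p^j<p^r$. Then $\nu=p^j\alpha^\vee/2$, and $s_y$ has eigenvalues $e^{\pm\pi\ii/p^{r-j}}$. So $\Sigma$ is a sequence together with its limit $1$. The isolated point with eigenvalues $e^{\pm\pi\ii/p^n}$ corresponds to the familiar cell $p^{n-1}-1\leq\lambda<p^n-1$.
\end{exmp}

\subsection{}
The proof of Theorem~\ref{thm:main} begins in Section~\ref{sec:points}, where $y$ is degenerated to a homomorphism $\bar y:\mathbb{G}_{a(r)}\to G$ that is homogeneous for $\nu$. Section~\ref{sec:uniform} uses the minimality of $\nu$ to bound the weights of the Jordan blocks of $u$ of size less than $p$, uniformly over all tilting modules. In Section~\ref{sec:blocks} this bound is applied to tensor powers, which makes it sharp. The sharp bound implies that the blocks can cancel neither in the character value nor in the passage from $\bar y$ back to $y$. This proves the theorem in Section~\ref{sec:bounds}. Section~\ref{sec:ideals} contains two results on tensor ideals, from which Theorem~\ref{thm:cells} is deduced in Section~\ref{sec:cells}.

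\begin{rem}
Several ingredients have earlier forms.
\begin{enumerate}
\item For regular nilpotent $x$ and $p\geq h$, Corollary~\ref{cor:G1} is the classical description of negligible tilting modules through a principal $SL_2$ (cf.\ \cite{GK}).
\item For $SL_2$, the numbers $\ch M(s_y)$ are the Frobenius--Perron dimensions in the higher Verlinde categories of \cite{BEO}. Newton \cite{Ne} studies the ideals obtained from these through a principal $SL_2$ when $p\geq\max(h,2h-4)$. Coulembier \cite{Cou} obtains results on the ideals for $GL_n$ when $p=2$.
\item Lemma~\ref{lem:steinberg} is a weak, graded relative of a conjecture of Coulembier and Flake on Steinberg modules \cite{CF1}, proved in \cite{CF2} and \cite{Sh}. We give a direct proof of what we need.
\item Symmetric groups were used in \cite{COT} to count summands of tensor powers, in a way similar to Proposition~\ref{prop:compare}.
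\end{enumerate}
\end{rem}

\begin{rem}
Our answers are expressed through the character of $T(\lambda)$. We do not give a rule for $s(\lambda)$ in terms of alcoves. In particular, we do not compare Corollary~\ref{cor:G1} with Kazhdan--Lusztig cells, or Theorem~\ref{thm:cells}(3) with the parametrization conjectured in \cite{AHR2}.
\end{rem}

\section{Additive points}\label{sec:points}
\subsection{}
Call a finite group scheme $E$ \emph{elementary} if it embeds in a vector group. If $E$ has order $p^n$, then $kE\cong k[u_1,\dots,u_n]/(u_1^p,\dots,u_n^p)$ as an algebra. With $J$ the augmentation ideal, the space $D(E)=\Hom(E,\Ga)$ is dual to $J/J^2$.

We use the following description of support varieties, due to Friedlander and Pevtsova \cite{FP}. An element $v\in J\setminus J^2$ determines a closed point of $\Proj\mathrm{H}^\bullet(E,k)$, which depends only on the line spanned by $v$ in $J/J^2$. For a finite group scheme $H$, every closed point of $\Proj\mathrm{H}^\bullet(H,k)$ is the image of such a point for some elementary $E\subseteq H$. This image lies in the support of an $H$-module $M$ if and only if $M$ is not free over $k[v]/(v^p)$.

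If $E\subseteq\Ga$, then $u\in J\setminus J^2$, since $u(1)=0$ and $u$ takes the value $1$ on $t^q\in D(E)$.

\begin{lem}\label{lem:points}
Every closed point of $\Proj\mathrm{H}^\bullet(H,k)$ is represented by the element $u$ attached to some subgroup scheme $E\subseteq H$ and some embedding $E\subseteq\Ga$.
\end{lem}
\begin{proof}
Choose $E\subseteq H$ elementary and minimal such that the point comes from $E$. Let $p^n$ be its order, and represent the point by a nonzero functional $\ell$ on $D(E)$. The maps $t\mapsto\ell(t^{p^i})^{1/p^i}$ are linear. So there is a nonzero $t\in D(E)$ with $\ell(t^{p^i})=0$ for $0\leq i\leq n-2$.

Let $K=\ker t$, a proper subgroup of $E$. The kernel of $D(E)\to D(K)$ is $D(E/K)$, which is spanned by the $t^{p^i}$, $i\geq0$. Suppose that $t,t^p,\dots,t^{p^{n-1}}$ were linearly dependent. Then $D(E/K)$ would be spanned by the $t^{p^i}$ with $i\leq n-2$, so $\ell$ would come from a functional on $D(K)$. This contradicts the minimality of $E$.

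Hence $t,\dots,t^{p^{n-1}}$ is a basis of $D(E)$. It follows that $E/K$ has order $p^n$, so $t$ is an embedding, and that $\ell$ is a multiple of $u|_{D(E)}$.
\end{proof}

\subsection{Fixed points}
Let $E\subseteq\Ga$ have order $p^r$. For an $E$-module $N$, set
\[
\cH(N)=\ker u/\im u^{p-1}.
\]
This functor is exact in the middle, and $\cH(N)=0$ if and only if $N$ is free over $k[u]/(u^p)$. The next lemma is a form of Smith localization. Fixed points are meant scheme-theoretically.

\begin{lem}\label{lem:fixed}
Let $E$ act on a finitely generated commutative $k$-algebra $A$. If $a\in A^E$ vanishes at every $E$-fixed closed point of $\Spec A$, then $a$ acts nilpotently on $\cH(A)$.
\end{lem}
\begin{proof}
First let $K\subsetneq E$, and let $N$ be an $E$-equivariant $k[E/K]$-module. We claim that $\cH(N)=0$. A suitable $p$-power of the monic additive polynomial defining $K$ is a monic additive polynomial $\tau\in k[E/K]$ of degree $q$. Since $\tau$ is additive, we have
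\[
u\tau-\tau u=\gamma\ \text{ on }N,\qquad\text{where }\gamma=\pm\sum_i u(\tau t^i)\,d_i\in kE .
\]
The coefficient of $d_0=1$ is $\pm1$, so $\gamma$ is a unit. It commutes with $u$. For $m\in\ker u$, induction on $j$ gives $u^j\tau^jm=j!\,\gamma^jm$. Taking $j=p-1$ proves the claim.

The algebra $A$ is a finite module over the finitely generated algebra $A^E$, so $\cH(A)$ is a finite $A^E$-module. Let $\mathfrak m$ be a maximal ideal of $A^E$ not containing $a$. The closed points above $\mathfrak m$ have proper stabilizers. Let $I\subseteq A$ be the ideal of the union of their orbits. The powers of $I$ induce a finite filtration of $A/\mathfrak m^nA$ whose layers are sums of modules as in the claim. Hence $\cH(A/\mathfrak m^nA)=0$ for all $n$.

Inverse limits of finite-dimensional spaces are exact and completion is flat, so $\cH(A)$ has zero completion at $\mathfrak m$. Thus $a$ vanishes on the support of $\cH(A)$.
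\end{proof}

\begin{lem}\label{lem:adapted}
Every additive point $y$ has an adapted rational cocharacter of minimal length, and it is unique up to conjugacy. For fixed $r$, only finitely many conjugacy classes arise.
\end{lem}
\begin{proof}
Suppose that $E$ has no fixed point on $G/B$. Apply Lemma~\ref{lem:fixed} to $A=\bigoplus_{n\geq0}H^0(2n\rho)$, whose only fixed closed point is the vertex. Then $\cH(A)$ is finite-dimensional, so $H^0(2n\rho)$ is free at $y$ for all large $n$. This is impossible, since its dimension $(2n+1)^{|\Phi^+|}$ is prime to $p$ when $p\mid n$.

So $y$ maps $E$ into a Borel subgroup, and hence into its unipotent radical. A large multiple of a cocharacter that is positive on the roots of this Borel subgroup is adapted to $y$.

If $y$ is trivial, then $\nu=0$. Otherwise put $n=(p^r)!$. Then $\nu$ is adapted exactly when the vector $(d_i^{\otimes n/i})_{i\geq1}\in\bigoplus_i\End(M_0)^{\otimes n/i}$ has only $\nu$-weights $\geq n$. Existence and uniqueness of a shortest such $\nu$ is Kempf's theorem \cite{Ke}.

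Finally, conjugate $y$ so that $\nu$ lies in $T$. Then $\nu$ is the shortest vector satisfying the inequalities $\langle\beta,\nu\rangle\geq i$, where $\beta$ runs over the $T$-weights occurring in $d_i\in\End(M_0)$. For fixed $r$ there are only finitely many such systems of inequalities.
\end{proof}

\subsection{Balanced pairs}
Write $\Gamma=\mathbb{G}_{a(r)}$. For a maximal torus $T'$ and $\mu\in X(T')$, let $P_\mu\supseteq T'$ be the parabolic subgroup whose roots are the $\alpha$ with $\langle\mu,\alpha^\vee\rangle\geq0$.

\begin{defn}\label{def:balanced}
A \emph{balanced pair} of height $r$ consists of a homomorphism $\bar y:\Gamma\to G$ and a rational cocharacter $\nu$ of $G$ such that:
\begin{enumerate}
\item on every $G$-module, $d_i$ is homogeneous of degree $i$ for $\nu$;
\item if $T'$ is a maximal torus containing $\nu$, and $\mu\in X(T')$ satisfies $\bar y(\Gamma)\subseteq P_\mu$, then $\langle\mu,\nu\rangle\geq0$.
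\end{enumerate}
The \emph{point} of the pair is $\exp(2\pi\ii\,\nu/p^r)\in\TC/W$.
\end{defn}

\begin{exmp}\label{ex:balanced}
Let $x(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. For $0\leq j<r$, the pair $\big(t\mapsto x(t^{p^j}),\ p^j\alpha^\vee/2\big)$ is a balanced pair of height $r$ for $SL_2$. We call it the \emph{$j$-th standard pair}. Balanced pairs of height $r$ for two groups $G'$ and $G''$ combine to a balanced pair for $G'\times G''$.
\end{exmp}

\begin{prop}\label{prop:limit}
Let $\nu$ be adapted to $y$ and of minimal length. On every $G$-module, $d_i$ raises $\nu$-weights by at least $i$. Its component $\bar d_i$ of degree $i$ is the operator $d_i$ of a homomorphism $\bar y:\Gamma\to G$, and $(\bar y,\nu)$ is a balanced pair with point $s_y$.
\end{prop}
\begin{proof}
Choose $n\geq1$ such that $\nu'=n\nu$ is a cocharacter, and let $f$ be the monic additive polynomial defining $E$. The equation $z^{np^r}f(z^{-n}t)=0$ defines a finite flat subgroup scheme $\mathcal E$ of $\Ga$ over $k[z]$. Its fiber at $z=0$ is $\Gamma$. Over $z\neq0$, the formula
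\[
y_z(t)=\nu'(z)\,y(z^{-n}t)\,\nu'(z)^{-1}=\sum_i t^iz^{-ni}\,\nu'(z)\,d_i\,\nu'(z)^{-1}
\]
defines a homomorphism from $\mathcal E$ to $G$. On $M_0$ it has determinant $1$, and it has no pole at $z=0$ because $\nu$ is adapted. By flatness it extends to a homomorphism $\mathcal E\to G$ over $k[z]$. So the formula has no pole on any $G$-module. Letting $\bar y$ be the fiber at $z=0$, we obtain all the assertions except condition (2) of Definition~\ref{def:balanced}.

Let $T'$ and $\mu$ be as in that condition. Let $\eta$ be the rational cocharacter of $T'$ corresponding to $\mu$ under the invariant form. Then $P_\mu$ preserves the descending filtration of $M_0$ by $\eta$-weights. Hence every $T'$-weight $\beta$ occurring in $\bar d_i\in\End(M_0)$ satisfies $\langle\beta,\eta\rangle\geq0$. The other weights $\beta$ occurring in $d_i$ satisfy $\langle\beta,\nu\rangle>i$. So $\nu+\epsilon\eta$ is adapted to $y$ for small rational $\epsilon>0$. Minimality of $\nu$ gives $\langle\mu,\nu\rangle=(\eta,\nu)\geq0$.
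\end{proof}

\section{A uniform bound on weights}\label{sec:uniform}
\subsection{}
By a \emph{graded module} we mean a finite-dimensional $\mathbb{Q}$-graded $\Gamma$-module on which $d_i$ has degree $i$. The degrees will be called weights, and $N\langle c\rangle$ denotes $N$ with its weights raised by $c$. A balanced pair makes every finite-dimensional $G$-module a graded module.

As a $k[u]$-module, a graded module is a sum of graded Jordan blocks. A block of size $j$ and \emph{center} $z$ has weights
\[
z-\tfrac{(j-1)q}{2},\quad z-\tfrac{(j-3)q}{2},\quad\dots,\quad z+\tfrac{(j-1)q}{2}.
\]
Call it \emph{short} if $j<p$. The top vectors of the short blocks give a basis of $\cH(N)$. Their bottom vectors give a basis of $\ker u^{p-1}/\im u$.

\begin{prop}\label{prop:uniform}
For each balanced pair there is a constant $C$ such that, for every tilting module $M$, all weights of $\cH(M)$ lie in $[-C,C]$.
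\end{prop}
\begin{proof}
Let $A=\bigoplus_\lambda H^0(\lambda)=k[G/U]$, where $U$ is the unipotent radical of $B$. This algebra is finitely generated. We claim that an element $a\in H^0(\lambda)$ that is homogeneous of positive $\nu$-weight vanishes at every $\Gamma$-fixed closed point $\xi$ of $\Spec A$.

Evaluation at $\xi$ is a $\Gamma$-fixed vector $v$ in the Weyl module $H^0(\lambda)^*$, and we may assume $v\neq0$. Since $G/U$ is dense in $\Spec A$, the vector $v$ lies in the closed cone over the orbit of the highest weight line. Let $v'$ be the nonzero component of $v$ of lowest $\nu$-weight. It lies in the same cone, being a limit of rescaled $\nu$-translates of $v$. It is fixed by $\Gamma$, because the $d_i$ are homogeneous.

The scheme-theoretic stabilizer of the line $kv'$ is a reduced parabolic subgroup, since ample line bundles on flag varieties are very ample \cite[II.8.5]{Ja}. It contains $\nu$ and $\bar y(\Gamma)$. Choose a maximal torus $T'$ in it containing $\nu$, and let $\mu$ be the $T'$-weight of $v'$. The stabilizer is then $P_\mu$, so $\langle\mu,\nu\rangle\geq0$. Thus all components of $v$ have weight $\geq0$. Since $a$ pairs only with vectors of negative weight, the claim follows.

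Choose generators $a_1,\dots,a_n$ of $A$, each lying in some $H^0(\lambda)$ and homogeneous for $\nu$. The elements $a_j^{p^r}$ are $\Gamma$-invariant, and $A$ is finite over the algebra they generate. Hence so is $\cH(A)$. By the claim and Lemma~\ref{lem:fixed}, those $a_j^{p^r}$ of positive weight act nilpotently on $\cH(A)$. So the weights of $\cH(A)=\bigoplus_\lambda\cH(H^0(\lambda))$ are bounded above by some $C$.

By exactness in the middle, the same bound holds for every module with a good filtration. Applying it to $M$ and to $M^*$ shows that all weights of short blocks of a tilting module $M$ lie in $[-C,C]$.
\end{proof}

\section{Jordan blocks}\label{sec:blocks}
\subsection{}
Regard $SL_2$-modules as graded modules through the $0$-th standard pair. We need three of them.
\begin{itemize}
\item The natural module $V$ has a basis $v_\pm$ of weights $\pm\frac12$, with $d_1v_-=v_+$.
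\item The Steinberg module $S=L(q-1)$ is isomorphic to $kC=k\Gamma/(u)$, with generator in weight $-\frac{q-1}{2}$. Here $C=\mathbb{G}_{a(r-1)}$. The socle of this algebra is spanned by $d_{q-1}$.
\item On $L=L(p-2)^{(r-1)}$, the operator $u$ has a single block, of size $p-1$ and center $0$, and $d_i=0$ for $0<i<q$.
\end{itemize}

\begin{lem}\label{lem:steinberg}
Let $N$ be a graded module such that the weights of $\cH(N^{\otimes n}\otimes V^{\otimes m})$ are bounded independently of $n,m\geq0$. Suppose that $\cH(N)_w\neq0$. Then $a=2w+q-1$ is a nonnegative integer, and $N\otimes V^{\otimes a}$ has a graded direct summand $S^{\oplus\dim\cH(N)_w}$.
\end{lem}
\begin{proof}
For a graded module $X$ and a weight $b$, the operator $d_{q-1}$ induces a linear map
\[
\theta:\cH(X)_b\longrightarrow X/uX .
\]
It has the following two properties.

(a) \emph{If $\theta$ has rank $l$, then $S\langle b+\frac{q-1}{2}\rangle^{\oplus l}$ is a summand of $X$.} Choose $x_1,\dots,x_l\in\ker u$ of weight $b$, and homogeneous functionals $\xi_1,\dots,\xi_l$ on $X/uX$, with $\xi_i(d_{q-1}x_j)=\delta_{ij}$. The $x_j$ define a map $(k\Gamma/(u))^{\oplus l}\to X$. The $\xi_i$ define a map $X\to\Hom_k(k\Gamma/(u),k)^{\oplus l}$. The composite is injective on the socle, so it is an isomorphism.

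(b) \emph{We have $\dim\cH(X\otimes V)_{b-1/2}\geq\dim\ker\theta$.} Let $x\in\ker u$ have weight $b$, and suppose $d_{q-1}x=ux'$ with $x'$ of weight $b-1$. On $X\otimes V$ the operator $u$ acts as $u\otimes1+d_{q-1}\otimes d_1$, so it kills $x\otimes v_--x'\otimes v_+$. This vector has weight $b-\frac12$, and it maps to $x$ under the $\Gamma$-map $X\otimes V\to X\otimes(V/kv_+)\cong X$. Thus the image of $\cH(X\otimes V)_{b-1/2}$ in $\cH(X)_b$ contains $\ker\theta$.

Now let $X_m=N\otimes V^{\otimes m}$, and let $\theta_m$ be the map $\theta$ on $Z_m=\cH(X_m)_{w-m/2}$. The self-dual module $S$ is a summand of $S\otimes S^*\otimes S$, and hence of $S^{\otimes n}$ for all odd $n$. So if $S\langle c\rangle$ is a summand of $X_m$, then $S\langle nc\rangle$ is a summand of $X_m^{\otimes n}$ for all odd $n$. Since $\cH(S)=S$, the hypothesis forces $c=0$. By (a), $\theta_m=0$ unless $m=a$. By (b), $\dim Z_{m+1}\geq\dim Z_m$ for all $m\neq a$.

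The hypothesis also gives $Z_m=0$ for large $m$. As $Z_0\neq0$, the number $a$ must be a nonnegative integer, and $Z_{a+1}=0$. By (b), $\theta_a$ is injective, so its rank is $\dim Z_a\geq\dim Z_0$. Now apply (a).
\end{proof}

\subsection{}
Fix a balanced pair for $G$ and a tilting module $M$. Combine this pair with the $0$-th and $(r-1)$-th standard pairs to get a balanced pair for $G\times SL_2\times SL_2$. Tensor products of tilting modules are tilting \cite[E.7]{Ja}. So any tensor product of copies of $M$, $V$ and $L$ is the restriction of a tilting module for this group. By Proposition~\ref{prop:uniform}, Lemma~\ref{lem:steinberg} applies both to $M$ and to $M\otimes L$.

\begin{prop}\label{prop:centers}
If a short block of $M$ has size $j$ and center $z$, then
\[
|z|\leq\tfrac12\big(\min(j,p-j)\,q-1\big).
\]
\end{prop}
\begin{proof}
By Lemma~\ref{lem:steinberg}, the top weight $z+\frac{(j-1)q}{2}$ is at least $-\frac{q-1}{2}$. Thus $z\geq-\frac12(jq-1)$.

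On $M\otimes L$ the operator $u$ acts as $u\otimes1+1\otimes u$. For $SL_2$, the module $L(j-1)\otimes L(p-2)$ is the sum of $L(p-j-1)$ and a module that is projective over the first Frobenius kernel. Hence $M\otimes L$ has a block of size $p-j$ and center $z$, and the same argument gives $z\geq-\frac12((p-j)q-1)$. Replacing $M$ by $M^*$ replaces $z$ by $-z$.
\end{proof}

\section{The upper and lower bounds}\label{sec:bounds}
\subsection{}
Let $b(M)=\dim\cH(M)$ be the number of short blocks of $M$.

\begin{prop}\label{prop:positive}
Let $s$ be the point of a balanced pair and let $M$ be tilting. If $b(M)=0$, then $\ch M(s)=0$. Otherwise $\ch M(s)$ is real, and $1\leq\ch M(s)\leq p\,b(M)$.
\end{prop}
\begin{proof}
A block of size $j$ and center $z$ contributes
\[
e^{2\pi\ii z/p^r}\,\frac{\sin(\pi j/p)}{\sin(\pi/p)}
\]
to $\ch M(s)$. This is zero for $j=p$. For a short block the ratio of sines lies in $[1,p]$, and Proposition~\ref{prop:centers} gives $|2\pi z/p^r|\leq\frac{\pi}{2}-\frac{\pi}{p^r}$. With $c=\sin(\pi/p^r)>0$ we obtain
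\[
c\,b(M)\leq\operatorname{Re}\ch M(s),\qquad|\ch M(s)|\leq p\,b(M).
\]
Suppose $b(M)>0$, and put $\delta=\ch M(s)\neq0$. For each $n\geq1$, the tilting module $M^{\otimes n}$ has a short block, since $\delta^n\neq0$. Hence $\operatorname{Re}(\delta^n)\geq c$ for all $n\geq1$. This forces $\delta$ to be real and at least $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $(\bar y,\nu)$ be the balanced pair of Proposition~\ref{prop:limit}. Write $u$ and $\bar u$ for the operators on $M$ attached to $y$ and $\bar y$. Thus $u$ is the sum of $\bar u$ and terms of degree greater than $q$. By Proposition~\ref{prop:positive}, it remains to show that $M$ is free at $y$ if and only if it is free at $\bar y$.

\emph{The upper bound.} We have $\operatorname{rank}u^{p-1}\geq\operatorname{rank}\bar u^{p-1}$. So if $M$ is free at $\bar y$, it is free at $y$.

\emph{The lower bound.} Put $c_1=\frac{q-1}{2}$ and $c_2=\frac{(p-1)q-1}{2}$. By Proposition~\ref{prop:centers}, the top weights of the short blocks of $\bar u$ lie in $[-c_1,c_2]$, and their bottom weights lie in $[-c_2,c_1]$. Therefore
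\begin{equation}\label{eq:window}
\text{a homogeneous element of }\ker\bar u^{p-1}\text{ of weight outside }[-c_2,c_1]\text{ lies in }\im\bar u .
\end{equation}
For $0\neq m\in M$, let $\operatorname{in}(m)$ be its nonzero component of lowest weight, and let $|m|$ be that weight. Put $|0|=\infty$. Suppose that $M$ is not free at $\bar y$. Choose a homogeneous $v\in\ker\bar u\setminus\im\bar u^{p-1}$. Its weight $w$ lies in $[-c_1,c_2]$.

Among the $m$ with $\operatorname{in}(m)=v$, choose one with $|um|$ maximal. We claim that $um=0$. If not, then $\operatorname{in}(um)$ is killed by $\bar u^{p-1}$, because $u^p=0$. Its weight exceeds $w+q>c_1$. By \eqref{eq:window}, it equals $\bar uv'$ for some homogeneous $v'$ of weight greater than $w$. Then $m-v'$ contradicts the choice of $m$.

Now assume that $M$ is free at $y$. Then $m=u^{p-1}m'$ for some $m'$, which we choose with $|m'|$ maximal. We have $|m'|+(p-1)q\leq w$, and equality would give $v\in\im\bar u^{p-1}$. So $\bar u^{p-1}\operatorname{in}(m')=0$ and
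\[
|m'|<w-(p-1)q\leq c_2-(p-1)q<-c_2 .
\]
By \eqref{eq:window}, $\operatorname{in}(m')=\bar uv''$ for some homogeneous $v''$. Then $m'-uv''$ contradicts the choice of $m'$. Hence $M$ is not free at $y$.

The statement about $V_H(M)$ now follows from Lemma~\ref{lem:points}. \qed

\section{Tensor ideals}\label{sec:ideals}
\subsection{}
We first show that a failure of $M\in\langle N\rangle$ which is visible in characters is also visible on a Frobenius kernel. We use two known results.

The first is the classification theorem of Benson, Iyengar, Krause and Pevtsova \cite{BIKP}. If $H$ is a finite group scheme and $V_H(M)\subseteq V_H(N)$, then $M$ lies in the thick tensor ideal generated by $N$ in the stable module category. For $N\neq0$ the same then holds in $D^b(H)$, since the ideal generated by $N$ there contains the projective modules.

The second concerns a rigid tensor triangulated category \cite[\S2]{Ba}. Let $f:F\to k$ be the fiber of the coevaluation $k\to N\otimes N^*$. If $X$ lies in the thick tensor ideal generated by $N$, then $f^{\otimes n}\otimes\mathrm{id}_X=0$ for some $n$.

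\begin{prop}\label{prop:detect}
For each $s\in\TC/W$ there is an $r\geq1$ with the following property. If $M$ and $N\neq0$ are tilting modules, $\ch M(s)\neq0$, and $\ch X(s)=0$ for all $X\in\langle N\rangle$, then $V_{G_r}(M)\not\subseteq V_{G_r}(N)$.
\end{prop}
\begin{proof}
Choose $r$ such that $\alpha(s)^{p^r}=1$ for every root $\alpha$ for which $\alpha(s)$ has $p$-power order. Let $\St_m$ be the $m$-th Steinberg module of a central cover of $G$. Then $R_m=\End(\St_m)$ is a $G$-algebra, and
\[
\ch R_m=\prod_{\alpha\in\Phi}\big(1+e^\alpha+\dots+e^{(p^m-1)\alpha}\big).
\]
By the choice of $r$, the Frobenius twist $R_m^{(r)}$ satisfies $\ch R_m^{(r)}(s)\neq0$ for all $m$.

Suppose that $V_{G_r}(M)\subseteq V_{G_r}(N)$, and form $f$ in $D^b(G)$. By the two results above, $g=f^{\otimes n}\otimes\mathrm{id}_M$ restricts to zero in $D^b(G_r)$ for some $n$. Induction from $G_r$ to $G$ is exact. So by Frobenius reciprocity, the composite of $g$ with
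\[
M\longrightarrow M\otimes k[G/G_r]=M\otimes k[G]^{(r)}
\]
is zero. Rational cohomology commutes with direct limits. Hence $k[G]$ may be replaced here by a finite-dimensional submodule $Y$ containing the constants.

For large $m$, the module $(Y/k)^*\otimes\St_m$ has a good filtration, by the tensor identity and Kempf vanishing. So $\Ext^1_G(Y/k,R_m)=0$, and the unit $k\to R_m$ extends to $Y$. Put $R=R_m^{(r)}$. Then the composite of $g$ with $M\to M\otimes R$ is zero. Tensoring with $R$ and using the multiplication of $R$, we get $g\otimes\mathrm{id}_R=0$.

It follows that $M\otimes R$ is a summand of $\operatorname{cone}(f^{\otimes n})\otimes M\otimes R$. So it lies in the thick tensor ideal of $D^b(G)$ generated by $N$. Recall that $D^b(G)$ is the bounded homotopy category of tilting modules. In it, the complexes whose minimal representative has all terms in $\langle N\rangle$ form a thick tensor ideal containing $N$. Hence $\ch(M\otimes R)$ is an integer combination of characters of modules in $\langle N\rangle$. It therefore vanishes at $s$, which is a contradiction.
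\end{proof}

\begin{cor}\label{cor:detect}
Let $M$ and $N$ be tilting modules with $M\notin\langle N\rangle$. If $N\neq0$, then $V_{G_r}(M)\not\subseteq V_{G_r}(N)$ for some $r$. In all cases there is an $s\in\Sigma$ with $\ch N(s)=0$ and $\ch M(s)\neq0$.
\end{cor}
\begin{proof}
If $N=0$, take $s=1$. Assume $N\neq0$. The characters of the indecomposable tilting modules form a basis of $\mathbb{C}[\TC/W]$, and those in $\langle N\rangle$ span an ideal $I$. Since $M$ is a summand of $M\otimes M^*\otimes M$, we have $M\in\langle M^{\otimes n}\rangle$ for all $n\geq1$. So no power of $\ch M$ lies in $I$. By the Nullstellensatz, there is a zero of $I$ at which $\ch M$ does not vanish. Now apply Proposition~\ref{prop:detect}, and then Theorem~\ref{thm:main}.
\end{proof}

\subsection{}
Let $\overline\Sigma\subseteq\TC/W$ be the closure of the set of points of all balanced pairs. It is compact and contains $\Sigma$. By Proposition~\ref{prop:positive} and continuity,
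\begin{equation}\label{eq:gap}
\ch M(s)\in\{0\}\cup[1,\infty)\quad\text{for all }s\in\overline\Sigma\text{ and all tilting }M .
\end{equation}
In particular, $\cP_s$ is a prime thick tensor ideal for every $s\in\overline\Sigma$. The next result will show that this ideal determines $s$.

\begin{prop}\label{prop:compare}
Let $s$ be the point of a balanced pair, and let $s'\in\overline\Sigma$ satisfy $\cP_{s'}\subseteq\cP_s$. Then $\ch M(s)\leq\ch M(s')$ for every tilting module $M$.
\end{prop}
\begin{proof}
Let $r$ be the height of the pair, and let $\sigma$ be the point of the $0$-th standard pair of height $r$. We work with the combined pair for $G\times SL_2$, whose point is $(s,\sigma)$. Tilting modules for this group are sums of outer tensor products of tilting modules. So their character values at $(s',\sigma)$ also lie in $\{0\}\cup[1,\infty)$. Moreover, such a value is nonzero whenever the value at $(s,\sigma)$ is nonzero.

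Let $b=b(M)$. We may assume $b\geq1$. Consider the tilting modules
\[
Q=S\otimes\bigoplus_{a=0}^{p^r-2}V^{\otimes a}\ \text{ for }SL_2,\qquad N=M\boxtimes Q\ \text{ for }G\times SL_2 .
\]
By Proposition~\ref{prop:centers}, every weight $w$ of $\cH(M)$ satisfies $2w+q-1\leq p^r-2$. So by Lemma~\ref{lem:steinberg}, the graded module $N$ has a summand $N_0=(S\otimes S)^{\oplus b}$.

Let $\kappa=(p-1)(b,b-1,\dots,1)$, a partition of $n=(p-1)b(b+1)/2\geq pb^2/4$. Its first column hook lengths are $p-1,2p-1,\dots,bp-1$, so it is a $p$-core. The corresponding Specht module $D$ for the symmetric group $\mathfrak S_n$ is therefore simple and projective. Let $\epsilon\in k\mathfrak S_n$ be a primitive idempotent for $D$. The hook length formula gives
\[
\dim D\geq\frac{n!}{(pb)^n}\geq\Big(\frac{n}{e\,pb}\Big)^n\geq\Big(\frac{b}{11}\Big)^n .
\]
Also $\epsilon(k^b)^{\otimes n}\neq0$, because $\kappa$ has $b$ rows.

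We claim that $\epsilon N_0^{\otimes n}$ has a short block. The composition factors of the $SL_2$-module $S\otimes S$ include $k$, and they have highest weights at most $2q-2<p^r$. By Steinberg's tensor product theorem, each is the restriction of a tilting module for $SL_2^{\,r}$ along the combination of the $r$ standard pairs. So $N_0$ has the same graded dimension as a tilting $SL_2^{\,r}$-module $Y$ with a summand $k^b$. The tilting module $\epsilon Y^{\otimes n}$ has a nonzero trivial summand. Hence Proposition~\ref{prop:positive} gives
\[
\sum_w\dim(\epsilon N_0^{\otimes n})_w\,e^{2\pi\ii w/p^r}=\sum_w\dim(\epsilon Y^{\otimes n})_w\,e^{2\pi\ii w/p^r}\neq0 .
\]
Blocks of size $p$ contribute zero to the left side, so the claim follows.

Since $\epsilon N_0^{\otimes n}$ is a summand of $\epsilon N^{\otimes n}$, the tilting module $\epsilon N^{\otimes n}$ has a short block. Its character is thus nonzero at $(s,\sigma)$, and hence at least $1$ at $(s',\sigma)$. The module $N^{\otimes n}$ has a summand $(\epsilon N^{\otimes n})^{\oplus\dim D}$. Therefore
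\[
\big(\ch M(s')\,\ch Q(\sigma)\big)^n\geq\dim D\geq(b/11)^n .
\]
Combining this with $\ch M(s)\leq pb$, we get
\[
\ch M(s)\leq11p\,\ch Q(\sigma)\,\ch M(s').
\]
The factor $11p\,\ch Q(\sigma)$ does not depend on $M$. Apply the inequality to $M^{\otimes m}$, take $m$-th roots, and let $m\to\infty$.
\end{proof}

\section{Weight cells}\label{sec:cells}
\subsection{Proof of Theorem~\ref{thm:cells}}
A thick tensor ideal is determined by the ideal that its characters span in the noetherian ring $\mathbb{C}[\TC/W]$. So every thick tensor ideal is of the form $\langle N\rangle$.

(1) Supports do not grow under tensor products or under passage to summands. This gives one implication, and the other is Corollary~\ref{cor:detect}.

(2) Let $\cP=\langle N\rangle$ be prime. We first show that $\cP=\cP_s$ for some $s\in\Sigma$. If $N=0$, take $s=1$. Otherwise consider the closed sets
\[
\{s\in\overline\Sigma\mid\ch N(s)=0,\ \ch M(s)\geq1\},\qquad M\notin\cP .
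\]
They are nonempty by Corollary~\ref{cor:detect}. By \eqref{eq:gap} and the primality of $\cP$, this family is closed under finite intersections. By compactness the sets have a common point $s_0$, and $\cP_{s_0}=\cP$.

Let $r$ be given by Proposition~\ref{prop:detect} for $s_0$. Let $\Sigma_r$ be the set of all $s_y$ for which $E$ has order at most $p^r$. It is finite by Lemma~\ref{lem:adapted}. A subgroup scheme of $G_r$ that embeds in $\Ga$ has order at most $p^r$. So Proposition~\ref{prop:detect} and Theorem~\ref{thm:main} show that for every $M\notin\cP$ there is an $s\in\Sigma_r$ with $\cP\subseteq\cP_s$ and $M\notin\cP_s$.

Suppose that none of these ideals $\cP_s$ equals $\cP$. For each $s\in\Sigma_r$ with $\cP\subseteq\cP_s$, pick $M_s\in\cP_s\setminus\cP$. Then $M=\bigotimes_sM_s$ contradicts the previous paragraph. So $\cP=\cP_s$ for some $s\in\Sigma$.

Next let $s'\in\overline\Sigma$, and let $s\in\Sigma$ be any point with $\cP_s=\cP_{s'}$. We show that $s=s'$. Let $N$ generate this ideal, and write $s'=\lim s_n$, where the $s_n$ are points of balanced pairs. By \eqref{eq:gap}, $\ch N(s_n)=0$ for large $n$, so $\cP_s\subseteq\cP_{s_n}$. Two applications of Proposition~\ref{prop:compare} give
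\[
\ch M(s_n)\leq\ch M(s)\leq\ch M(s')
\]
for all tilting $M$. In the limit $\ch M(s)=\ch M(s')$, and tilting characters separate the points of $\TC/W$. Hence $s=s'$. This proves that $\overline\Sigma=\Sigma$ and that $s\mapsto\cP_s$ is injective.

(3) For a tilting module $N$, put $\Sigma(N)=\{s\in\Sigma\mid\ch N(s)\neq0\}$. By \eqref{eq:gap}, this set is open and closed in $\Sigma$.

Let $M=T(\lambda)$. The class $\{N\mid M\notin\langle N\rangle\}$ is a proper thick tensor ideal, by the Krull--Schmidt theorem. It is prime, because $M\in\langle N\rangle\cap\langle N'\rangle$ implies $M\in\langle M\otimes M\rangle\subseteq\langle N\otimes N'\rangle$. By (2), it equals $\cP_{s(\lambda)}$ for a unique $s(\lambda)\in\Sigma$. The defining property shows that $s(\lambda)=s(\mu)$ if and only if $\lambda$ and $\mu$ lie in the same weight cell.

Let $N$ generate $\cP_{s(\lambda)}$. The open set $\Sigma(M)\setminus\Sigma(N)$ contains $s(\lambda)$. If $s$ lies in this set, then $N\in\cP_s$ gives $\cP_{s(\lambda)}\subseteq\cP_s$, and $M\notin\cP_s$ gives the reverse inclusion. So $s=s(\lambda)$, and $s(\lambda)$ is isolated.

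Conversely, let $s$ be isolated. Then $Z=\{s'\in\Sigma\mid s'\neq s,\ \cP_s\subseteq\cP_{s'}\}$ is compact. For each $s'\in Z$ there is a module in $\cP_{s'}\setminus\cP_s$, and its character vanishes on a neighborhood of $s'$ in $\Sigma$. A finite tensor product of such modules has a character that vanishes on $Z$ but not at $s$. The same then holds for one of its indecomposable summands $T(\lambda)$. Since $T(\lambda)\notin\cP_s$, we have $\cP_s\subseteq\cP_{s(\lambda)}$. Since $\ch T(\lambda)$ does not vanish at $s(\lambda)$, we have $s(\lambda)\notin Z$. Therefore $s(\lambda)=s$. \qed

\subsection{}
For $s,s'\in\Sigma$, write $s'\preceq s$ if $\ch M(s')\geq\ch M(s)$ for all tilting modules $M$. By Proposition~\ref{prop:compare}, this is equivalent to $\cP_{s'}\subseteq\cP_s$.

\begin{cor}\label{cor:lattice}
The map $\langle N\rangle\mapsto\Sigma(N)$ is an inclusion-preserving bijection from the thick tensor ideals onto the open and closed subsets of $\Sigma$ that are downward closed for $\preceq$.
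\end{cor}
\begin{proof}
By Corollary~\ref{cor:detect}, $\Sigma(M)\subseteq\Sigma(N)$ if and only if $M\in\langle N\rangle$. It remains to prove surjectivity. Let $Y$ be open, closed and downward closed, and let $s\in Y$. For each $s'\notin Y$ there is a module in $\cP_{s'}\setminus\cP_s$. As $\Sigma\setminus Y$ is compact, a finite tensor product $N_s$ of such modules satisfies $s\in\Sigma(N_s)\subseteq Y$. As $Y$ is compact, a finite direct sum $N$ of the $N_s$ satisfies $\Sigma(N)=Y$.
\end{proof}

\subsection{The set $\Sigma$ for groups of exponential type}
Following \cite{Fr}, say that $G$ is \emph{of exponential type} if there is a $G$-equivariant morphism $\exp:\mathcal{N}_1\to G$ with two properties. First, $t\mapsto\exp(tx)$ is a homomorphism with differential $x$. Second, every homomorphism $\mathbb{G}_{a(r)}\to G$ is the restriction of a homomorphism $\Ga\to G$ of the form
\begin{equation}\label{eq:exp}
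t\longmapsto\exp(tx_0)\exp(t^px_1)\cdots\exp(t^{p^{r-1}}x_{r-1})
\end{equation}
for a unique commuting tuple $(x_i)$ in $\mathcal{N}_1$. This holds for $GL_n$ in every characteristic \cite{SFB}, and for simple simply connected groups in good characteristic \cite{So2}.

\begin{prop}\label{prop:explicit}
Let $G$ be of exponential type. Then $\Sigma$ consists of the elements $(\psi\circ\alpha^\vee)(e^{\pi\ii/p^r})$, where $r\geq1$ and $\psi:SL_2\to G$ is a homomorphism such that $t\mapsto\psi(x(t))$ has the form \eqref{eq:exp}.
\end{prop}
\begin{proof}
We have seen that $\Sigma=\overline\Sigma$, so $\Sigma$ is the set of points of balanced pairs.

Given $\psi$, let $\bar y$ be its restriction to $\Gamma$, and let $\nu=\frac12\psi\circ\alpha^\vee$. Suppose that $\bar y(\Gamma)\subseteq P_\mu$, as in Definition~\ref{def:balanced}. Then $x_0\in\Lie(P_\mu)$. Both $P_\mu$ and its Lie algebra are defined by the existence of limits under a cocharacter, so equivariance gives $\exp(tx_0)\in P_\mu$. Removing this factor and repeating, we find that $\psi$ maps the upper triangular subgroup $B_2\subseteq SL_2$ into $P_\mu$. An extremal vector of weight $\mu$ in a Weyl module therefore spans a $B_2$-stable line in an $SL_2$-module. So $\langle\mu,\nu\rangle\geq0$, and the pair is balanced.

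Conversely, let $(\bar y,\nu)$ be balanced, and extend $\bar y$ to $y:\Ga\to G$ by \eqref{eq:exp}. By uniqueness, $x_i$ has $\nu$-weight $p^i$. So the restriction of $y$ to $\mathbb{G}_{a(r')}$ forms a balanced pair with $\nu$ for every $r'\geq r$. On a given tilting module $u=0$ for large $r'$, so Lemma~\ref{lem:steinberg} shows that its weights lie in $\frac12\mathbb{Z}$. Hence $2\nu$ is a cocharacter, and $y$ and $2\nu$ define a homomorphism $B_2\to G$.

Consider the $SL_2$-equivariant $G$-bundle $SL_2\times^{B_2}G$ on $\mathbb{P}^1$. By Grothendieck's theorem (see \cite{As} for arbitrary characteristic), it is induced from $\mathcal O(1)$ by a cocharacter $\eta$. At the base point, the Harder--Narasimhan filtrations of the associated vector bundles are the filtrations by $\eta$-weights. They are $SL_2$-stable, so $B_2$ maps into the parabolic subgroup defined by $\eta$. We may thus assume that $\eta$ and $\nu$ lie in a common maximal torus.

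Let $M_0(j)$ be the $\eta$-weight space of weight $j$ in $M_0$, viewed as a subquotient for $B_2$. Its bundle is a sum of copies of $\mathcal O(j)$, so its determinant has $\nu$-weight $-\frac j2\dim M_0(j)$. The character $\mu=\sum_jj\cdot\det M_0(j)$ corresponds to $\eta$ under the trace form of $M_0$. So $P_\mu$ is the parabolic subgroup defined by $\eta$, and
\[
0\leq\langle\mu,\nu\rangle=-\tfrac12\sum_jj^2\dim M_0(j).
\]
Hence $\eta=0$ and the bundle is trivial. Morphisms $\mathbb{P}^1\to G$ are constant, so the equivariant structure is a homomorphism $\psi:SL_2\to G$ extending $B_2\to G$.
\end{proof}

\begin{exmp}
For $G=GL_n$, the condition on $\psi$ says that $d_{p^j}$ acts as zero on $k^n$ for $j\geq r$. So $\Sigma$ consists of the classes with eigenvalues $e^{\pi\ii w_1/p^r},\dots,e^{\pi\ii w_n/p^r}$, where $r\geq1$ and $w_1,\dots,w_n$ are the weights of a direct sum of simple $SL_2$-modules of highest weights less than $p^r$.
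\end{exmp}

\end{document}
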